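\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\mfL}{\mathfrak{L}}
\newcommand{\mfD}{\mathfrak{D}}
\newcommand{\mfU}{\mathfrak{U}}
\newcommand{\mfsl}{\mathfrak{sl}}
\newcommand{\mfgl}{\mathfrak{gl}}
\newcommand{\msD}{\mathsf{D}}
\newcommand{\msK}{\mathsf{K}}
\newcommand{\msP}{\mathsf{P}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
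\newcommand{\eps}{\epsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\begin{center}
\Large{\textbf{On the flatness and the center of deformed double current algebras}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
Abstract: We prove the Poincar\'e--Birkhoff--Witt theorem for the deformed double current algebra of every complex simple Lie algebra $\g$, and we determine its center for all values of the parameters. For every $\g\neq\mfsl_2$, we show that its double current and Kac--Moody presentations agree and that it embeds into the affine Yangian. The main step is the PBW theorem for all untwisted affine Yangians outside type $A_1^{(1)}$, including those which are not simply laced.

\tableofcontents

\section{Introduction}

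Deformed double current algebras are meant to quantize the universal central extension $\wh{\g[u,v]}$ of $\g\otimes\C[u,v]$, where $\g$ is a complex simple Lie algebra. They have two definitions. One, due to Guay, gives an algebra $\msD(\g)$ with generators of Kac--Moody type. The other gives an algebra $\mfD(\g)$ built from the current algebras $\g[u]$ and $\g[v]$. Guay and Yang \cite[Theorem 2.1]{GY} showed that $\msD(\g)\cong\mfD(\g)$ when $\g$ has rank at least $3$. Their theorem does not determine the size of this algebra: even the injectivity of $\mfU(\g[v])\to\mfD(\g)$ is left as a conjecture in \cite[\S2.2]{GY}. In ranks $1$ and $2$ they expected that further relations would be needed.

Much more is known in type $A$. Guay \cite{G2} proved a PBW theorem for $\mfsl_n$, $n\ge4$, using Cherednik algebras. Other constructions are given in \cite{Co,EKR,Kal}. Gaiotto, Rap\v{c}\'ak and Zhou \cite{GRZ} proved a PBW theorem for a $\mfgl_n$ version, for all $n$, and embedded it into a version of the affine Yangian. For affine Yangians themselves, the PBW theorem was obtained in simply laced types by Guay, Regelskis and Wendlandt \cite{GRW2} and by Yang and Zhao \cite{YZ}. We know of no earlier proof for $\mfD(\g)$ outside type $A$, or for affine Yangians which are not simply laced.

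Our main result is Theorem \ref{main}. It states that $\mfD(\g)$ is a flat deformation of $\mfU(\wh{\g[u,v]})$ for every simple $\g$. In types $A_2$, $B_2$ and $G_2$ the relations of \cite{GY} turn out to be sufficient, and for $\mfsl_2$ we add three. For $\g\neq\mfsl_2$, the theorem also gives the isomorphism $\msD(\g)\cong\mfD(\g)$ and identifies $\mfD(\g)$, up to one central variable, with an explicit subalgebra of the affine Yangian. The conjecture just mentioned follows. For $\mfsl_2$ we do not give a Kac--Moody presentation or such an embedding. Finally, Theorem \ref{center} describes the whole center, of which \cite{GY} constructed one element in general, and two infinite families for special parameters in type $A$.

Outside type $A$, everything rests on the PBW theorem for affine Yangians (Theorem \ref{pbwY}). Its proof does not use vertex representations, the coproduct or shuffle algebras. We lift four vector fields to derivations of the Yangian. They generate enough symmetry to carry any failure of the PBW property down to degree zero, where highest weight modules exclude it.

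\section{The deformed double current algebra of $\g$}

Let $\g$ be a finite-dimensional complex simple Lie algebra, with Cartan subalgebra $\h$, simple roots $\al_1,\dots,\al_N$ and highest root $\theta$. Put $\al_0=-\theta$ and let $(c_{ij})_{i,j=0}^N$ be the affine Cartan matrix. We normalize the invariant form by $(\theta,\theta)=2$; another choice would only rescale the parameter and the generators. Choose root vectors with $(X_\al,X_{-\al})=1$ and put
\[
H_\al=[X_\al,X_{-\al}],\qquad X_i^\pm=X_{\pm\al_i},\qquad H_i=H_{\al_i},\qquad e=X_\theta,\qquad f=X_{-\theta}.
\]

Let $A=\C[u,v]$, $\m=(u,v)$ and $\z=\Omega^1(A)/dA$. By \cite{KL}, the universal central extension of $\g\otimes A$ is
\begin{equation}\label{uce}
\mfL=(\g\otimes A)\oplus\z,\qquad [xa,yb]=[x,y]ab+(x,y)\,b\,da .
\end{equation}
Set $\{a,b\}=a_vb_u-a_ub_v$. The map $b\,da\mapsto\{a,b\}$ identifies $\z$ with $A$, compatibly with the action of Hamiltonian vector fields. We grade $\mfL$ by giving $u,v,du,dv$ degree $1$.

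Write $S(a,b)=ab+ba$. For an orthonormal basis $(\eps_k)$ of $\g$, put
\begin{equation}\label{q}
q(x,y)=\frac14\sum_kS([x,\eps_k],[\eps_k,y])=\frac14\sum_kS([x,[y,\eps_k]],\eps_k)\in\mfU(\g).
\end{equation}
This expression is symmetric and $\g$-equivariant. If $\g=\mfsl_n$, put $x\circ y=xy+yx-\frac2n(x,y)\mathrm{Id}\in\mfsl_n$. In the other types put $x\circ y=0$.

\begin{definition}\label{defD}
Let $\la,\mu\in\C$. The algebra $\mfD_{\la,\mu}(\g)$ is generated by an element $Z$ and by elements $x(a)$, bilinear in $x\in\g$ and in $a\in A$ of degree at most $2$. We write $x=x(1)$, $K(x)=x(v)$, $Q(x)=x(u)$ and $P(x)=x(uv)$. The relations are $[x,y(a)]=[x,y](a)$, $[x,Z]=0$ and, for linear forms $a,b$,
\begin{equation}\label{rel}
[x(a),y(b)]=[x,y](ab)+\{a,b\}\big((x,y)Z+\la q(x,y)+\mu\,x\circ y\big).
\end{equation}
If $\g=\mfsl_2$ we also impose, for linear forms $a$,
\begin{equation}\label{sl2}
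[e(a),e(a^2)]=0,\qquad[Z,x(a)]=0,\qquad[K(x),Z_2]=(4\mu^2-\la^2)x .
\end{equation}
Here $Z_2$ is the case $s=2$ of
\begin{gather*}
Z_s=\frac1{\dim\g}\sum_k\big([K(\eps_k),\eps_k(u^s)]-\la q_s(\eps_k,\eps_k)\big),\\
q_s(x,y)=\frac14\sum_k\sum_{p+r=s-1}S\big([x,\eps_k](u^p),[\eps_k,y](u^r)\big).
\end{gather*}
We put $\mfD_\la(\g)=\mfD_{\la,0}(\g)$.
\end{definition}

By Proposition \ref{classical} below, $Q$ and $K$ extend to homomorphisms from $\g[u]$ and $\g[v]$. Thus $x(u^s)$ and $Z_s$ make sense for all $s\ge1$. The next lemma allows us to compare Definition \ref{defD} with \cite{GY}.

\begin{lemma}\label{tensor}
If $N\ge2$, the vectors $f\otimes X_i^+$, $1\le i\le N$, generate the kernel of the form $\g\otimes\g\to\C$ as a $\g$-module.
\end{lemma}
\begin{proof}
The submodule $M$ which they generate lies in the kernel, as $\theta$ is not simple. Grade $\g=\g_{-2}\oplus\dots\oplus\g_2$ by $\ad H_\theta$, so that $\g_2=\C e$. The subalgebra $\g_{\le0}$ stabilizes $\C f$, hence also $W=\{y: f\otimes y\in M\}$. Since $W$ contains the $X_i^+$, it contains $\h$, and then $\g_{\le0}$. The $\g_0$-module $\g_1$ is generated by simple root vectors, so $W\supset\g_{\le1}$. The vector $f\otimes e$ generates $\g\otimes\g$, and we have just shown that its class modulo $M$ is a lowest weight vector of weight zero. So $M$ has codimension at most $1$.
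\end{proof}

In \cite[Definitions 2.2 and 5.1]{GY} one takes the two current algebras and an equivariant map $P$, and imposes \eqref{rel} only for $[K(X_\al),Q(X_{\al'})]$ with $\al\neq-\al'$. For $N\ge2$, Lemma \ref{tensor} then produces the invariant element $Z$ and all of \eqref{rel}. So for $N\ge 2$ our algebra is the one defined by their relations, with $\mu=\beta-\la/2$ in their notation.

\begin{definition}\label{defKM}
For $N\ge2$, the algebra $\msD_\la(\g)$ is generated by $\mfU(\g[u])$ and two elements $\msK,\msP$, with the following relations for $h\in\h$ and $1\le i\le N$:
\begin{gather}
[h,\msK]=-\theta(h)\msK,\quad[X_i^-,\msK]=0,\quad\ad(X_i^+)^{1-c_{i0}}\msK=0=\ad(\msK)^{1-c_{0i}}X_i^+,\label{k1}\\
[h,\msP]=-\theta(h)\msP,\quad[X_i^-,\msP]=0,\label{k2}\\
[yu,\msK]=[y,\msP]-\la q(y,f)\quad\text{for }y=X_i^+,\,X_i^-,\,H_i,\label{k3}\\
[X_i^+,\msP]=0\ \text{ if }c_{i0}=0,\qquad[\msP,\msK]=\la\msK f.\label{k4}
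\end{gather}
\end{definition}

The algebra $\mfD_{\la,\mu}(\g)$ is generated by $\g$, $K(\g)$ and $Q(\g)$. We filter it by giving these spaces degrees $0$, $1$ and $1$.

\begin{theorem}\label{main}
Let $\g$ be a complex simple Lie algebra and let $\la,\mu\in\C$.
\begin{enumerate}
\item[(i)] The assignment $x\mapsto x$, $xv\mapsto K(x)$, $xu\mapsto Q(x)$ defines an isomorphism $\pi:\mfU(\mfL)\to\gr\mfD_{\la,\mu}(\g)$.
\item[(ii)] If $\g\neq\mfsl_2$, the assignment $xu^s\mapsto x(u^s)$, $\msK\mapsto K(f)$, $\msP\mapsto P(f)$ defines an isomorphism $\varphi:\msD_\la(\g)\to\mfD_\la(\g)$. The relations \eqref{k4} and the cases $y=X_i^-,H_i$ of \eqref{k3} follow from the others.
\item[(iii)] If $\g\neq\mfsl_2$ and $\la\neq0$, then $\mfD_\la(\g)\otimes\C[\bc]$ is isomorphic to the subalgebra of the affine Yangian generated by all its Drinfeld generators except $x_{0,0}^-$.
\end{enumerate}
\end{theorem}

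Guay's generators at the node $0$ are $\mathsf X_{0,0}^+=\msK$ and $\mathsf X_{0,1}^+=\msP-\la\omega_0^+$, with $\omega_0^+\in\mfU(\g)$ as in \cite[Definition 2.1]{GY}. His relations, as rewritten in \cite[\S2.1]{GY}, belong to the list \eqref{k1}--\eqref{k4} and include all those not declared redundant in (ii). Thus (ii) contains \cite[Theorem 2.1]{GY}.

Theorem \ref{main} is proved in the next four sections.

\section{The classical limit}

\begin{proposition}\label{classical}
For $\la=\mu=0$, the relations of Definition \ref{defD} present the Lie algebra $\mfL$. Those which involve only the elements $x,x(u),x(u^2)$ present $\g[u]$.
\end{proposition}
\begin{proof}
We prove the first claim; the same argument with $A=\C[u]$ and $\z=0$ proves the second. Let $\wt\mfL$ be the Lie algebra so presented. It is graded, its positive part is generated in degree $1$, and the surjection $\wt\mfL\to\mfL$ is bijective in degrees at most $2$. Let $d\ge3$ and identify the two algebras in degrees less than $d$, by induction. Below, $a,b,c\in\m$ are homogeneous and all identities take place in degree $d$. The space $\wt\mfL_d$ is spanned by the brackets $[xa,y\,bc]$ and $[xa,\zeta]$, with $a$ linear and $\zeta\in\z$.

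\textbf{Step 1: invariants.} The brackets $[xa,\zeta]$ have no $\g$-invariant component. The invariant component of $[xa,yb]$ has the form $(x,y)\langle a,b\rangle$. The symbol $\langle a,b\rangle$ is skew, and the Jacobi identity gives $\langle ab,c\rangle+\langle bc,a\rangle+\langle ca,b\rangle=0$. These are the defining relations of $\z=HC_1(A)$, see \cite{KL}. So $\wt\mfL_d\to\mfL_d$ is injective on invariants. It remains to prove injectivity on each weight space of nonzero weight.

\textbf{Step 2: $N\ge2$.} Take $h\in\ker\theta$ with $(h,h)=1$. Then $b\,da=[ha,hb]$ commutes with $ec$, since $ha$ and $hb$ do. By equivariance, all brackets $[xc,\zeta]$ vanish.

For a weight $\gamma\ne0$, let $E_\gamma$ be the span of the brackets $[ha,X_\gamma bc]$ with $h\in\h$; it is zero if $\gamma$ is not a root. For non-proportional roots $\al,\beta$,
\[
[ha,[X_\al,X_\beta]bc]=\al(h)[X_\al ab,X_\beta c]+\beta(h)[X_\al b,X_\beta ac].
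\]
Varying $h$, we see that every bracket $[X_\al a,X_\beta b]$ of degree $d$ lies in $E_{\al+\beta}$.

The other spanning brackets of nonzero weight, outside the $E_\gamma$, are $[X_\al a,y\,bc]$ with $y\in\h$ or $y=X_\al$. Since $N\ge2$, the root $\al$ is a sum of two roots. Hence $y$ is a combination of brackets $[X_\beta,X_{\beta'}]$ with $\beta,\beta'\neq\pm\al$ and $\beta+\beta'\in\{0,\al\}$. Both terms of
\[
[X_\al a,[X_\beta b,X_{\beta'}c]]=[[X_\al,X_\beta]ab,X_{\beta'}c]+[X_\beta b,[X_\al,X_{\beta'}]ac]
\]
are zero or involve non-proportional roots. So $E_\gamma$ is the whole $\gamma$-weight space.

Let $\gamma$ be a root. Since $[ha,h'b]\in\z$, we have $\gamma(h')[ha,X_\gamma bc]=\gamma(h)[h'b,X_\gamma ac]$. Fix $h_0$ with $\gamma(h_0)=1$ and put $F(a,b)=[h_0a,X_\gamma b]$. Then $E_\gamma$ is spanned by the $F(a,bc)$ with $a\in\{u,v\}$, and
\begin{equation}\label{FF}
F(a,bc)=F(b,ac).
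\end{equation}
This leaves one spanning vector for each monomial of degree $d$, as required.

\textbf{Step 3: $\g=\mfsl_2$.} Let $h=H_\theta$ and $G(a,b)=[ea,eb]$. Applying $\ad(ha)$ to $[eb,ec]=0$ gives $G(ab,c)=-G(b,ac)$. If $d\ge4$, then moving a product $aa'$ in one step or in two gives $G(b,aa'c)=0$. If $d=3$, then $G(ab,c)$ is symmetric in $a,b,c$, so it vanishes by the first relation in \eqref{sl2}.

Thus $2\theta$ is not a weight. Applying $\ad f$ to $G=0$ shows that $F(a,b)=\frac12[ha,eb]$ is symmetric. The Jacobi identity gives
\begin{equation}\label{phi}
[b\,da,ec]=2F(a,bc)-2F(b,ac).
\end{equation}
It suffices to show that the left side vanishes, for then \eqref{FF} holds and we conclude as before. It vanishes if $c\in\m^2$, since $ec$ is then a sum of brackets of elements commuting with $b\,da$. So let $c$ be linear.

If $d=3$, use the second relation in \eqref{sl2}.

If $d=4$, the left side is $\phi(\{a,b\},c)$ for a bilinear map $\phi$ on linear forms. Sum \eqref{phi} over the cyclic permutations of $(c^2,b,c)$. As $c^2dc$ is exact, we get $\{c,b\}\phi(c,c)=0$, so $\phi$ is alternating. The third relation in \eqref{sl2} says that $\phi(u,v)=0$.

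If $d\ge5$, we may assume that $b$ is linear and that $a=a'a''$ with $a'\in\m$, $a''\in\m^2$. The symmetry of $F$ and the case $c\in\m^2$ of \eqref{FF} give
\[
F(a,bc)=F(bc,a'a'')=F(a',bca'')=F(b,ac).\qedhere
\]
\end{proof}

The leading terms of the relations of $\mfD_{\la,\mu}(\g)$ are the relations at $\la=\mu=0$. So $\pi$ is well defined and surjective, and it is bijective when $\la=\mu=0$.

The following elementary fact will be used several times.

\begin{lemma}\label{vdm}
Let $R$ be a polynomial or partly Laurent polynomial ring over $\C$, let $a\in R$ be nonconstant, let $W$ be a vector space and let $\xi$ be a linear operator on $W\otimes R$. If $p\in\Sym(W\otimes R)$ is killed by the derivations extending $a^m\xi$ for all large $m$, then $p\in\Sym(\ker\xi)$.
\end{lemma}
\begin{proof}
We may assume that $p\in\Sym^n(W\otimes R)\subset W^{\otimes n}\otimes R^{\otimes n}$. With subscripts denoting tensor factors, $\sum_ia_i^m\xi_ip=0$ for $n$ consecutive values of $m$. The determinant of this Vandermonde system is a nonzero element of the domain $R^{\otimes n}$. Hence $\xi_ip=0$ for every $i$.
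\end{proof}

\section{The PBW theorem for affine Yangians}

In this section $N\ge2$. Put $b_{ij}=(\al_i,\al_j)/2$. The affine Yangian $Y$ has generators $x_{i,r}^\pm,h_{i,r}$ for $0\le i\le N$, $r\ge0$, and relations
\begin{gather}
[h_{i,r},h_{j,s}]=0,\qquad[x_{i,r}^+,x_{j,s}^-]=\delta_{ij}h_{i,r+s},\label{y1}\\
[h_{i,0},x_{j,s}^\pm]=\pm2b_{ij}x_{j,s}^\pm,\qquad
[h_{i,r+1},x_{j,s}^\pm]-[h_{i,r},x_{j,s+1}^\pm]=\pm b_{ij}S(h_{i,r},x_{j,s}^\pm),\label{y2}\\
[x_{i,r+1}^\pm,x_{j,s}^\pm]-[x_{i,r}^\pm,x_{j,s+1}^\pm]=\pm b_{ij}S(x_{i,r}^\pm,x_{j,s}^\pm),\label{y3}\\
\sum_{\sigma\in\mathfrak S_m}\ad(x_{i,r_{\sigma(1)}}^\pm)\cdots\ad(x_{i,r_{\sigma(m)}}^\pm)\,x_{j,s}^\pm=0\qquad(i\ne j,\ m=1-c_{ij}).\label{y4}
\end{gather}
It is filtered by giving $x_{i,r}^\pm$ and $h_{i,r}$ degree $r$.

Let $R=\C[t^{\pm1},z]$ and let $\mft$ be the universal central extension of $\g\otimes R$, given by \eqref{uce} with $R$ in place of $A$. We grade it by the degree in $z$. Its degree zero part is $\wh\g=\g[t^{\pm1}]\oplus\C\bc$, where $\bc=t^{-1}dt$. The leading terms of \eqref{y1}--\eqref{y4} are satisfied in $\mft$ by
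\begin{equation}\label{tgen}
x_{i,r}^\pm=X_{\pm\al_i}t^{\pm\delta_{i0}}z^r,\qquad h_{i,r}=H_{\al_i}z^r+\delta_{i0}z^rt^{-1}dt .
\end{equation}

In fact these leading terms present $\mft$ (see \cite{MRY,GRW2}). We recall the argument, which works in all our types. The Lie algebra $\mfs$ which they define is perfect, graded by the affine root lattice, and integrable over $\wh\g$. Its nonzero degrees are positive or negative, and include no proper multiple of a simple root. Reducing the height by simple reflections shows that every degree of nonzero norm is conjugate to a simple root. The map $\mfs\to\g\otimes R$ is therefore bijective in these degrees. Its kernel lies in the isotropic degrees, so it is central, and $\mfs\cong\mft$ by universality.

\begin{theorem}\label{pbwY}
The resulting surjection $\mfU(\mft)\to\gr Y$ is an isomorphism.
\end{theorem}

Define a linear map $T:\h\oplus\C\bc\to Y$ by $T(h_{i,0})=h_{i,1}-\frac12h_{i,0}^2$. Then $[T(h),x_{j,r}^\pm]=\pm\al_j(h)x_{j,r+1}^\pm$ for $h\in\h$, while $\bc$ and $T(\bc)$ are central. We use three published results.
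\begin{enumerate}
\item[(A)] \cite[Theorem 2.13]{GNW} The algebra $Y$ is presented by its generators with $r\le1$, subject to $[h_{i,1},h_{j,1}]=0$, the instances of \eqref{y1}--\eqref{y3} of degree at most $1$, and the instances of \eqref{y4} of degree $0$.
\item[(B)] \cite{Le} In a Yangian of finite type the $h_{i,r}$ are algebraically independent. Multiplication identifies that Yangian with the tensor product of its three subalgebras generated by the $x^-_{i,r}$, the $h_{i,r}$ and the $x^+_{i,r}$.
\item[(C)] \cite{Dr,GRW1} There is a $\g$-equivariant linear map $J$ from $\g$ to the finite Yangian $Y(\g)$, and hence to $Y$, such that for $h\in\h$
\[
J(h)=T(h)+\nu(h),\qquad\nu(h)=\frac14\sum_{\al>0}\al(h)S(X_\al,X_{-\al}).
\]
\end{enumerate}

\subsection{Derivations of $Y$}

For $p=\sum p_rz^r\in\C[z]$ write $x_j^\pm(p)=\sum p_rx_{j,r}^\pm$. For a tuple of polynomials $\bp=(\bp_0,\dots,\bp_N)$, the formulas
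\[
D_\bp(x_j^\pm(p))=\pm x_j^\pm(\bp_jp),\qquad D_\bp(h_{j,r})=0
\]
respect \eqref{y1}--\eqref{y4}. So they define a derivation of $Y$, and likewise of the Yangian of any subdiagram. Let $D_k=D_{(z^k,0,\dots,0)}$. By \eqref{tgen}, it lifts the action of the vector field $z^kt\partial_t$ on $\mft$.

Define $\ell_{i,n}$ by $\log(1+\sum_rh_{i,r}w^{-r-1})=\sum_{n\ge1}\ell_{i,n}w^{-n}/n$. Relations \eqref{y2} say that conjugation by $1+\sum_rh_{i,r}w^{-r-1}$ multiplies the argument of $x_j^\pm(p)$ by $(w-z\pm b_{ij})/(w-z\mp b_{ij})$. They are therefore equivalent to
\begin{equation}\label{log}
[\ell_{i,n},x_j^\pm(p)]=\pm x_j^\pm\big(((z+b_{ij})^n-(z-b_{ij})^n)\,p\big).
\end{equation}

To lift $t^{\pm1}\partial_z$ we need one computation.

\begin{lemma}\label{symm}
In $Y$, we have $[T(h),h't]=[T(h'),ht]$ for $h,h'\in\h$. Moreover $[J(f),ft]=(ft)\cdot f$.
\end{lemma}
\begin{proof}
Consider the equivariant maps $\g\otimes\g\to Y$ given by
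\[
q'(x,y)=\frac14\sum_kS([x,\eps_k],[\eps_k,y]t),\qquad B(x,y)=[J(x),yt]+q'(x,y).
\]
Since $f$ commutes with the negative root vectors,
\[
[\nu(h),ft]=\frac14\sum_{\al>0}\al(h)S([X_\al,f]t,X_{-\al})=-q'(h,f).
\]
As $ft=x_{0,0}^+$, this gives
\begin{equation}\label{B}
B(h,f)=[T(h),x_{0,0}^+]=-\theta(h)x_{0,1}^+ .
\end{equation}
If $\theta(h)=0$, applying $\ad e$ yields $B(h,H_\theta)=0$. The kernel of $B$ is stable under the adjoint group. Hence $B(h,H_\al)=0$ whenever $\al$ is long and $\al(h)=0$.

Compose $B|_{\h\otimes\h}$ with any linear functional on $Y$ and write the result as $(h,Lh')$. Then $H_\al$ is an eigenvector of $L$ for each long root $\al$, and these vectors span $\h$. If two long roots are neither orthogonal nor proportional, their sum or difference is a long root, so they have the same eigenvalue. The eigenspaces of $L$ are thus mutually orthogonal, and $L$ is symmetric. Therefore $B(h,h')$ is symmetric. So are $q'(h,h')$ and $[\nu(h),h't]$, which depend on $h,h'$ only through the products $\al(h)\al(h')$. This proves the first claim.

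By \eqref{y1}, $f$ commutes with $x_{0,1}^+$. Applying $\ad f$ to \eqref{B} with $h=H_\theta$ gives $B(f,f)=0$. Finally $\sum_k[f,\eps_k]\otimes[\eps_k,f]=\sum_k[f,[f,\eps_k]]\otimes\eps_k=-2f\otimes f$, so $q'(f,f)=-(ft)\cdot f$.
\end{proof}

\begin{lemma}\label{der}
For $m=0,\pm1$, the action of $t^m\partial_z$ on $\mft$ lifts to a derivation $\partial_m$ of $Y$ which lowers the filtration by $1$.
\end{lemma}
\begin{proof}
We use (A). Let $\partial_m$ kill the generators of degree $0$. On a generator of degree $1$, define it by applying $t^m\partial_z$ to \eqref{tgen}; the result lies in $\wh\g$. A relation of degree $1$ consists of a relation of $\mft$ and of terms in $\mfU(\wh\g)$, so it is respected.

The only remaining relation can be written $[T(h_{i,0}),T(h_{j,0})]=0$. It is clearly respected for $m=0$. As $T(\bc)$ is central, for $m=\pm1$ we need
\[
[T(h),h't^m]=[T(h'),ht^m]\qquad(h,h'\in\h).
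\]
For $m=1$ this is Lemma \ref{symm}. For $m=-1$, apply the anti-involution of $Y$ which exchanges $x^+_{i,r}$ with $x^-_{i,r}$ and fixes $h_{i,r}$. It sends $ht$ to $ht^{-1}$, up to a nonzero scalar independent of $h$.
\end{proof}

\subsection{The map $\mfU(\wh\g)\to Y$ is injective}

The next proof follows the usual pattern for triangular decompositions, as in \cite{He}. We use (B) in place of a computation with the Serre relations.

\begin{lemma}\label{deg0}
The homomorphism $\mfU(\wh\g)\to Y$ is injective.
\end{lemma}
\begin{proof}
Let $\wt Y$ be defined by \eqref{y1} and \eqref{y2} alone. By \eqref{log} and the diamond lemma, $\wt Y=F^-\otimes Y^0\otimes F^+$. Here $F^\pm$ is the free algebra on the $x_{i,r}^\pm$, and $Y^0$ is the polynomial ring on the $h_{i,r}$, or equivalently on the $\ell_{i,n}$.

Any two distinct nodes $i,j$ form a diagram of finite type, with Yangian $Y_{ij}$. Let $F_{ij}^\pm\subset F^\pm$ be the free algebra on the generators at these nodes, and let $N_{ij}^\pm$ be the kernel of $F_{ij}^\pm\to Y_{ij}$. The derivations $D_\bp$ act on $Y_{ij}$, so \eqref{log} gives $[\ell_{k,n},N_{ij}^-]\subset N_{ij}^-$ for all $k$. We also have
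\[
[x_{k,r}^+,N_{ij}^-]\subset N_{ij}^-Y^0 .
\]
Indeed, the left side is zero if $k\neq i,j$. Otherwise it lies in $F_{ij}^-\otimes\C[h_{k,0},h_{k,1},\dots]$ and vanishes in $Y_{ij}$, so (B) applies.

Let $I^\pm$ be the ideal of $F^\pm$ generated by all the $N_{ij}^\pm$. We have shown that $I^-Y^0F^+$ is a two-sided ideal of $\wt Y$. By symmetry, so is $F^-Y^0I^+$. Their sum contains the relations \eqref{y3} and \eqref{y4}. Hence $Y$ has a quotient $(F^-/I^-)\otimes Y^0\otimes(F^+/I^+)$.

It follows that for every $\Lambda\in(\h\oplus\C\bc)^*$ there is a $Y$-module, graded by the root lattice, with a nonzero highest weight vector of weight $\Lambda$. For $\Lambda$ outside countably many hyperplanes the Shapovalov form is nondegenerate \cite{KK}, so this vector generates a Verma module over $\wh\g$. The direct sum of these Verma modules is faithful over $\mfU(\wh\g)$.
\end{proof}

\subsection{Proof of Theorem \ref{pbwY}}

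Let $I$ be the kernel of $\mfU(\mft)\to\gr Y$. It is graded. The derivations $D_1,\partial_0,\partial_{\pm1}$ show that $I$ is stable under the vector fields $zt\partial_t$, $\partial_z$, $t^{\pm1}\partial_z$, and so under their brackets. For $m\ge1$,
\[
\big[[zt\partial_t,t^{\pm1}\partial_z],\,t^{\pm m}\partial_z\big]=\mp(m+1)\,t^{\pm(m+1)}\partial_z .
\]
So $I$ is stable under $t^m\partial_z$ for all $m\in\Z$. If $I\neq0$, a nonzero homogeneous $p\in I$ of least degree is killed by all these fields. Using symmetrization, we regard $p$ as an element of $\Sym(\mft)$.

The center of $\mft$ has a basis consisting of $\bc$ and the elements $\zeta_{k,r}=\frac{z^{r+1}}{r+1}t^{k-1}dt$ for $k\in\Z$, $r\ge0$. We have
\[
t^m\partial_z(\zeta_{k,r})=r\,\zeta_{k+m,r-1}\quad(r\ge1),\qquad t^m\partial_z(\zeta_{k,0})=\delta_{k+m,0}\,\bc,\qquad t^m\partial_z(\bc)=0.
\]
Identify $\mft$ with $\C\bc\oplus\big((\g\oplus\C)\otimes R\big)$ by $\zeta_{k,r}\mapsto t^kz^r$. Only finitely many $\zeta_{k,0}$ occur in $p$, so the term $\delta_{k+m,0}\bc$ does not arise for large $m$. Apply Lemma \ref{vdm}, with $a=t$ and $\xi=\partial_z$, to the coefficient of each power of $\bc$ in $p$. We obtain
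\[
p\in\Sym(\wh\g)[\zeta_{k,0}:k\in\Z].
\]
On this ring $t^m\partial_z$ acts as $\bc\,\partial/\partial\zeta_{-m,0}$. So $p$ involves no $\zeta_{k,0}$, that is, $p\in\mfU(\wh\g)$. This contradicts Lemma \ref{deg0}.\qed

\section{Connection with the affine Yangian}\label{sec:emb}

We keep the assumption $N\ge2$ and prove Theorem \ref{main} for $\mu=0$. If $\la\ne0$, rescaling $u$ and $Z$ reduces us to $\la=1$.

\subsection{The embedding of $\mfD_1(\g)$ into $Y$}

\begin{proposition}\label{Phi}
There is a homomorphism $\Phi:\mfD_1(\g)\to Y$ which is the identity on $\g$ and satisfies
\[
\Phi(K(x))=xt,\quad\Phi(Q(e))=x_{0,1}^-,\quad\Phi(P(x))=J(x)+\bc x,\quad\Phi(Z)=T(\bc)+\tfrac12\bc^2.
\]
\end{proposition}
\begin{proof}
The current algebra is presented by $\g$ and one lowest weight vector subject to \eqref{k1}, see \cite[Lemma 2.2]{GY}. By \eqref{y1}, \eqref{y2} and \eqref{y4}, the element $x_{0,1}^-$ satisfies the opposite relations. So $eu\mapsto x_{0,1}^-$ defines a homomorphism $\g[u]\to Y$. We map $\g[v]$ to $\g[t]$.

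It remains to check \eqref{rel} for $[K(x),Q(y)]$. Both sides are equivariant, so it suffices to take the cyclic vector $x\otimes y=f\otimes e$. The left side is
\[
h_{0,1}=T(\bc-H_\theta)+\tfrac12(\bc-H_\theta)^2=-\Phi(P(H_\theta))+\Phi(Z)+\nu(H_\theta)+\tfrac12H_\theta^2 .
\]
By \eqref{q} and the symmetry of $q$, we have $q(f,e)=\frac14\sum_kS(L\eps_k,\eps_k)$ with $L=\frac12S(\ad e,\ad f)$. The operator $L$ acts on $X_\al$ by $|(\al,\theta)|/2$, on $H_\theta$ by $2$, and on $\ker\theta$ by $0$. Hence $q(f,e)=\nu(H_\theta)+\frac12H_\theta^2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii), and of (i) for $N\ge2$, $\mu=0$]
The algebra $\mfD_1(\g)$ is $\Z$-graded, with $K$ of weight $1$ and $Q$ of weight $-1$. On each weight space, our filtration agrees after reindexing with the one for which $\deg K=0$ and $\deg Q=1$. So we may use the latter, which $\Phi$ respects.

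By Theorem \ref{pbwY}, $\gr\Phi\circ\pi$ is a map $\mfU(\mfL)\to\mfU(\mft)$. Its values on generators show that it is induced by the inclusion
\[
A\subset R,\qquad v=t,\quad u=zt^{-1}.
\]
The map $\mfL\oplus\C\bc\to\mft$ is injective, because $d$ embeds $\z$ into $\Omega^2(A)\subset\Omega^2(R)$ and kills $\bc$. Hence $\pi$ is bijective and $\mfD_1(\g)\otimes\C[\bc]\to Y$ is injective.

Its image is generated by $\g,x_{0,0}^+,x_{0,1}^-$ and $\bc$, and it contains $T(\h)$. Brackets with $T(\h)$ produce every $x_{i,r}^\pm$ other than $x_{0,0}^-$. Then \eqref{y1} and $h_{0,0}=\bc-H_\theta$ give every $h_{i,r}$.
\end{proof}

\begin{corollary}
For $N\ge2$, the algebras $\mfU(\g[u])$ and $\mfU(\g[v])$ embed into $\mfD_\la(\g)$. The assignment $x\mapsto x$, $J(x)\mapsto P(x)$ embeds $Y(\g)$ into $\mfD_1(\g)$.
\end{corollary}
\begin{proof}
The shifts $J(x)\mapsto J(x)+sx$ are automorphisms of $Y(\g)$, and $\bc$ is central. So $J(x)\mapsto J(x)+\bc x$ defines a homomorphism $Y(\g)\to\Phi(\mfD_1(\g))$. The three associated graded maps come from the inclusions of $\g[u]$, $\g[v]$ and $\g[uv]$ into $\mfL$.
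\end{proof}

\subsection{Equivalence of the two presentations}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
All the relations of Definition \ref{defKM} except the last are immediate in $\mfD_\la(\g)$. The last one, $[P(f),K(f)]=\la K(f)f$, holds in $\mfL$ if $\la=0$. If $\la=1$, it follows from Lemma \ref{symm} and the injectivity of $\Phi$. So $\varphi$ is well defined.

Let $\msD'$ be the algebra defined by \eqref{k1}, \eqref{k2} and the case $y=X_i^+$ of \eqref{k3}. It suffices to invert $\msD'\to\mfD_\la(\g)$. Relations \eqref{k1} give a homomorphism $\g[v]\to\msD'$ with $fv\mapsto\msK$. The subalgebra generated by $\g[u]$ and $\g[v]$ is locally finite under $\ad\g$, and it contains every $[X_i^+,\msP]$ by \eqref{k3}. So, by \eqref{k2}, $\msP$ generates a finite-dimensional module of lowest weight $-\theta$. As in \cite[Lemma 2.3]{GY}, we obtain an equivariant map $P:\g\to\msD'$ with $P(f)=\msP$.

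The equivariant map $x\otimes y\mapsto[xv,yu]-P([x,y])-\la q(x,y)$ kills each $f\otimes X_i^+$. By Lemma \ref{tensor}, it equals $(x,y)Z$ for an invariant element $Z\in\msD'$. The relations of Definition \ref{defD} therefore hold in $\msD'$, and this gives the inverse.
\end{proof}

\section{The algebra of type $A$ with two parameters}

Let $\g=\mfsl_n$ with $n\ge2$. We complete the proof of Theorem \ref{main}(i) using Guay's Schur--Weyl modules, which are the tool of \cite{G2} for $n\ge4$. In this section $\la,\mu$ are indeterminates of degree $2$. Definition \ref{defD} then gives a graded $\C[\la,\mu]$-algebra $\mfD$. Put
\[
\tau=2\mu+\tfrac{n\la}2,\qquad\tau'=2\mu-\tfrac{n\la}2 .
\]

\begin{proposition}\label{typeA}
The algebra $\mfD$ is free over $\C[\la,\mu]$. The action of $SL_2$ on $A$ induces an action on $\mfD$ fixing $Z$. The elements $Z_s$ commute with $\g[u]$, and
\begin{equation}\label{KZ}
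[K(x),Z_s]=\frac{\tau\tau'}n\,s(s-1)\,x(u^{s-2}).
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1: the modules.} Let $M_l=\big(\C[\la,\mu][u_1,\dots,u_l]\otimes(\C^n)^{\otimes l}\big)^{\mathfrak S_l}$. Let $s_{ij}$ exchange $u_i$ and $u_j$, and consider the commuting Dunkl operators
\[
v_i=\tau\frac{\partial}{\partial u_i}+\la\sum_{j\ne i}\frac1{u_i-u_j}(1-s_{ij}).
\]
Let $x(a)$ act on $M_l$ by $\sum_ia(u_i,v_i)x^{(i)}$, where $uv$ is read as $\frac12S(u_i,v_i)$. Let $Z$ act by $\tau'l/n$. With $g_{ij}=(u_i^s-u_j^s)/(u_i-u_j)$, we have
\begin{equation}\label{dunkl}
[v_i,u_j^s]=-\la g_{ij}s_{ij}\quad(i\neq j),\qquad[v_i,u_i^s]=\tau su_i^{s-1}+\la\sum_{j\ne i}g_{ij}s_{ij}.
\end{equation}

Fix $x,y\in\g$ and let $w=xy+yx$, a matrix. Let $\Pi$ be the flip of $\C^n\otimes\C^n$, and put
\[
\sigma=\tfrac14(w\otimes1+1\otimes w-2x\otimes y-2y\otimes x)\Pi .
\]
On $M_l$ the operators $s_{ij}$ and $\Pi^{(ij)}$ agree. Writing $P_s(x)=\frac12\sum_iS(v_i,u_i^s)x^{(i)}$, we get from \eqref{dunkl}
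\[
[K(x),y(u^s)]=P_s([x,y])+\frac{\tau s}2\sum_iu_i^{s-1}w^{(i)}+\la\sum_{i\ne j}g_{ij}\sigma^{(ij)}.
\]
On the other hand,
\[
\sum_k[x,\eps_k]\otimes[\eps_k,y]=(xy\otimes1+1\otimes yx-x\otimes y-y\otimes x)\Pi,\qquad\sum_k[x,\eps_k][\eps_k,y]=nxy+(x,y).
\]
So $q_s(x,y)$ acts by $\sum_{i\ne j}g_{ij}\sigma^{(ij)}+\frac s4\sum_iu_i^{s-1}(nw+2(x,y))^{(i)}$. Therefore
\begin{equation}\label{model}
[K(x),y(u^s)]=P_s([x,y])+\la q_s(x,y)+s\mu\,(x\circ y)(u^{s-1})+(x,y)\frac{s\tau'}n\sum_iu_i^{s-1}.
\end{equation}

The case $s=1$ gives \eqref{rel}. In general \eqref{model} shows that $Z_s$ acts by $\frac{s\tau'}n\sum_iu_i^{s-1}$. This operator commutes with $\g[u]$ and satisfies \eqref{KZ}. For a linear form $a$ the operators $a(u_i,v_i)$ commute with each other, because $[v_i,u_j]=[v_j,u_i]$. So \eqref{sl2} also holds when $n=2$, and $M_l$ is a $\mfD$-module.

\textbf{Step 2: freeness.} For each monomial $a\in\m$, choose an equivariant lift $x\mapsto\wt x(a)$ of $x\mapsto xa$ to the free Lie algebra on $\g u\oplus\g v$, of the same degree. Put $\wt x(1)=x$. Choose a basis of $\z$ consisting of elements $b\,da$ with monomials $a,b\in\m$, and lift $b\,da$ to $\frac1{\dim\g}\sum_k[\wt\eps_k(a),\wt\eps_k(b)]$. By Proposition \ref{classical} and the graded Nakayama lemma, the ordered monomials in these lifts span $\mfD$.

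Suppose that a nontrivial $\C[\la,\mu]$-linear combination of these monomials kills every $M_l$. As $M_l$ is torsion free, we may assume that some coefficient is not divisible by $\la$. Specialize $\la$ to $0$, and $\mu$ to a nonzero number at which this coefficient does not vanish.

The action now comes from the Lie algebra $\mfgl_n\otimes\mathcal W$, where $\mathcal W$ is the Weyl algebra with $[v,u]=\tau\neq0$. By equivariance, $\wt x(a)$ becomes $x\otimes\wh a$, where $\wh a\in\mathcal W$ has leading term $a$. The lift of $b\,da$ becomes $\frac1n\mathrm{Id}\otimes[\wh a,\wh b]$, with leading term $\frac\tau n\mathrm{Id}\otimes\{a,b\}$. So the lifts become linearly independent in $\mfgl_n\otimes\mathcal W$, and their ordered monomials are independent in its enveloping algebra.

That enveloping algebra embeds into $\prod_l(\mathrm{End}(\C^n)\otimes\mathcal W)^{\otimes l}$ by the iterated coproducts. A matrix differential operator which kills $M_l$ is zero, since the elements of $M_l$ have arbitrary jets at a point with distinct coordinates. This is a contradiction. Hence the ordered monomials form a basis of $\mfD$, and $\bigoplus_lM_l$ is faithful.

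\textbf{Step 3: consequences.} By faithfulness, the identities for $Z_s$ hold in $\mfD$. Step 1 used only the action of $\mathfrak S_l$, the relations $[u_i,u_j]=[v_i,v_j]=0$, and the case $s=1$ of \eqref{dunkl}, which implies the other cases. These are preserved by the diagonal action of $SL_2$ on the pairs $(u_i,v_i)$. So for $g\in SL_2$ the elements $x(g\cdot a)$ and $Z$ satisfy the defining relations on every $M_l$, and hence in $\mfD$.
\end{proof}

The basis of Step 2 is homogeneous, so $\pi$ is bijective for every specialization of $\la$ and $\mu$. This completes the proof of Theorem \ref{main}.

\section{The center of $\mfD_{\la,\mu}(\g)$}

Call the parameters \emph{critical} if $\g=\mfsl_n$ and $n\la=\pm4\mu$, or if $\g$ is not of type $A$ and $\la=0$. For $n\ge4$, the first condition and an analogue of \eqref{KZ} were found in \cite[\S6]{GY}.

\begin{theorem}\label{center}
Let $\g$ be any complex simple Lie algebra. If the parameters are not critical, the center of $\mfD_{\la,\mu}(\g)$ is the polynomial ring $\C[Z]$. If they are critical, it is a polynomial ring on elements whose symbols form a basis of $\z\cong\C[u,v]$.
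\end{theorem}

Outside type $A$ we need one more property of $Y$. The determinant in its proof is computed type by type in \cite{AGW}; we only need that it is nonzero.

\begin{lemma}\label{inner}
For $N\ge2$, each derivation $D_\bp$ of $Y$ is the commutator with a linear combination of the $\ell_{i,n}$.
\end{lemma}
\begin{proof}
By \eqref{log}, we must show that the matrix $(2\sinh(b_{ij}\partial_z))_{i,j}$ acts surjectively on $\C[z]^{N+1}$. A nonzero power series in $\partial_z$ is surjective on $\C[z]$, so it suffices to show that the determinant is nonzero. We have
\[
(2\sinh(b_{ij}s))_{i,j}=sC+\tfrac{s^3}{24}C'+O(s^5),\qquad C_{ij}=(\al_i,\al_j),\quad C'_{ij}=(\al_i,\al_j)^3 .
\]
The symmetric matrix $C$ has corank $1$. Its kernel is spanned by $(a_i)$, where $a_0=1$ and $\theta=\sum_{i\ge1}a_i\al_i$. So the coefficient of $s^{N+3}$ in the determinant is a nonzero multiple of
\[
\sum_{i,j}a_ia_jC'_{ij}=\Big\|\sum_{i\ge1}a_i\al_i^{\otimes3}-\theta^{\otimes3}\Big\|^2 .
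\]
This is positive, because $\al_1\otimes\al_1\otimes\al_2$ occurs in $\theta^{\otimes3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{center}]
\textbf{Step 1.} The center of $\mfU(\mfL)$ is $\Sym(\z)$. Indeed, view an invariant in $\Sym(\mfL)$ as a polynomial in $\g\otimes A$ with coefficients in $\Sym(\z)$. Its top homogeneous part is killed by the operators $u^m\ad x$ of $\g\otimes A$, for all $m$ and $x$. By Lemma \ref{vdm}, that part has degree zero.

So by Theorem \ref{main}(i), the symbol $\overline w$ of a central element $w$ lies in $\Sym(\z)$. The element $Z=Z_1$ is central, by Section \ref{sec:emb} or Proposition \ref{typeA}. The group $SL_2$ acts rationally on $\mfD_{\la,\mu}(\g)$ by filtered automorphisms. For $N\ge2$ this is clear from \eqref{rel}, and for $\mfsl_2$ it is part of Proposition \ref{typeA}.

\textbf{Step 2: critical parameters.} Outside type $A$ the algebra is $\mfU(\mfL)$, and we are done. In type $A$ we have $\tau\tau'=0$, so every $Z_s$ is central by Proposition \ref{typeA}. Its symbol $u^sdv$ generates the irreducible $SL_2$-module $\z_{s+1}$. So the associated graded algebra of the center is all of $\Sym(\z)$. Central lifts of a homogeneous basis of $\z$ are then free polynomial generators.

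\textbf{Step 3: other parameters.} We claim that $\overline w$ is killed by $u^{2k+1}\partial_v$ and $v^{2k+1}\partial_u$ for all $k\ge0$.

In type $A$, Proposition \ref{typeA} shows that for $s\ge2$ the derivation $\ad Z_s$ induces a nonzero multiple of $u^{s-2}\partial_v$ on $\mfU(\mfL)$. An $SL_2$-conjugate of it induces a nonzero multiple of $v^{s-2}\partial_u$. This proves the claim.

In the other types we may take $\la=1$. By Theorem \ref{main}(iii), $\Phi(w)$ commutes with all the $h_{i,r}$. By Lemma \ref{inner}, it is killed by every $D_k$. The case $k=0$ says that the center is fixed by the diagonal torus of $SL_2$. Being a rational $SL_2$-module, the center is then fixed by $SL_2$. So $\overline w$ is $SL_2$-invariant. It is also killed by
\[
z^kt\partial_t=(uv)^k(v\partial_v-u\partial_u),
\]
which is proportional to the Hamiltonian field of $(uv)^{k+1}$. The forms of degree $2k+2$ are an irreducible $SL_2$-module, so all their Hamiltonian fields kill $\overline w$. The claim follows.

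Now apply Lemma \ref{vdm} to $\z\cong A$, first with $(a,\xi)=(u^2,u\partial_v)$ and then with $(v^2,v\partial_u)$. It shows that $\overline w$ is a polynomial in the element $1\in A$, which is the symbol of $Z$. Subtracting the corresponding polynomial in $Z$ lowers the degree of $w$. By induction, $w\in\C[Z]$.
\end{proof}

\end{document}
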